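# The twist conjecture and the ribbon conjecture for Artin groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two Artin generating sets of an Artin group that have the same reflections differ by elementary twists and conjugation. This is the strong twist conjecture of Jones, Mangioni and Sartori. It contains the 2002 conjecture of Brady, McCammond, Mühlherr and Neumann, and it solves the isomorphism problem for reflection-preserving isomorphisms. We also prove Godelle's ribbon conjecture for all Artin groups.

## 1. Introduction

Let $(A,S)$ be an Artin system with $S$ finite, labels $m_{st}$, Coxeter group $W$, and pure subgroup $P=\ker(A\to W)$. Its set of *reflections* $R_S$ consists of the conjugates of elements of $S$. The *defining graph* $\Gamma=\Gamma_S$ joins $s,t$ when $m_{st}<\infty$. The words *irreducible* and *component* refer instead to the Dynkin graph, which joins $s,t$ when $m_{st}\ne2$.

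For $Q\subseteq S$, let $Q^\perp$ be the set of generators outside $Q$ that commute with $Q$. If $Q$ is *spherical*, meaning that $W_Q$ is finite, let $\Delta_Q$ be its Garside element.

Suppose $S=B\sqcup Q\sqcup Q^\perp\sqcup C$, where $Q$ is irreducible and spherical, $B,C\ne\emptyset$, and no edge of $\Gamma$ joins $B$ to $C$. Replacing $B$ by $\Delta_QB\Delta_Q^{-1}$ gives a new Artin generating set [BMMN]. This is an *elementary twist*. Write $S\sim U$ if $U$ is obtained from $S$ by elementary twists and conjugations. Twisting $B$ by $\Delta_Q^{-1}$ amounts to twisting $C$ and conjugating, so $\sim$ is symmetric.

**Theorem A (strong twist conjecture).** *If $S$ and $U$ are Artin generating sets of $A$ with $R_S=R_U$, then $S\sim U$.*

A *move from* $J\subseteq S$ is an element $g=\Delta_Q^{\pm1}$, where $Q$ is irreducible and spherical and $J\subseteq Q\cup Q^\perp$. It leads to $g^{-1}Jg\subseteq S$. A *$J$-ribbon* is a product of successive moves starting from $J$. These are the same elements as the ribbons of Paris and Godelle.

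**Theorem B (ribbon conjecture).** *Let $J,Y\subseteq S$ and $g\in A$.*

1. *If $g^{-1}Jg\subseteq S$, then $g$ is a $J$-ribbon.*
2. *If $g^{-1}A_Jg\subseteq A_Y$, then $g=rh$, where $r$ is a $J$-ribbon, $r^{-1}Jr\subseteq Y$ and $h\in A_Y$.*

Call $\varphi\in\operatorname{Aut}(A)$ *pure* if $\varphi(s)$ is $P$-conjugate to $s$ for every $s\in S$.

**Theorem C.** *Let $\varphi$ be a pure automorphism.*

1. *On each spherical subset of $S$, it agrees with conjugation by an element of $P$.*
2. *If $\Gamma$ is complete, it is conjugation by an element of $P$.*
3. *In all cases, $\varphi(S)\sim S$.*

**Corollary D.** *Two Artin systems admit an isomorphism matching their sets of reflections if and only if their defining graphs are twist equivalent. This is decidable. For every Artin system, the group of automorphisms preserving $R_S$ is finitely generated.*

### Previous results

The first assertion of Corollary D is [BMMN, Conjecture 8.2]. For large type it follows from the solution of the isomorphism problem in that class [V, MV].

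Theorem A was conjectured in [JMS]. Assuming a ribbon property, that paper reduces the connected case to graphs without separating vertices. It proves the conjecture when the resulting pieces are right-angled, belong to certain large-type classes, or have type $A_n$, $B_n$ or $D_n$ with $D_5$ excluded. Paris and Soroko added $D_5$ [PS]. To my knowledge it remained open even for $E_6,E_7,E_8$.

Theorem B was known for spherical type [P, G1], FC type [G2], dimension two [G3], and types $\widetilde A$ and $\widetilde C$ [H]. Its case $|J|=1$ was reduced to complete graphs in [JMS].

In 2026, Fioravanti proved the twist conjecture for Coxeter groups:

**Theorem 1.1** [F, Theorem A]. *Let $S,U$ be Coxeter generating sets of $W$ such that every spherical subset of $U$ of size at most two is conjugate into $S$. Then $S$ and $U$ differ by elementary twists and a conjugation. Here twists use the longest element of $W_Q$ in place of $\Delta_Q$.*

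Pure automorphisms act trivially on $W$, so this theorem says nothing about them. We use it only in §7, to deduce Theorem A from Theorem C.

We do not treat isomorphisms that fail to preserve reflections. Whether isomorphic Artin groups always have twist equivalent graphs is now equivalent to whether they always admit a reflection-preserving isomorphism.

### Method

We use the categorical action of Heng and Licata [HL]. The idea of measuring spherical cosets by harmonic extensions of cohomology classes, and of studying them through convex hulls of classes of subobjects, comes from OpenAI's proofs of the $K(\pi,1)$ and parabolic intersection conjectures [O1, O2]. Those papers treat particular framed objects. We need general objects and two-sided degree bounds, and §3 proves the required theorem directly.

Lemma 3.1 adapts arguments of [BT] and [HW], and Lemma 5.1 uses an inequality in the style of [K]. The use of splittings and slides in §6 is inspired by [MT] and [JMS].

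## 2. Preliminaries

### 2.1. Coxeter groups

Write $\bar g$ for the image of $g\in A$ in $W$, and $\mathbf w\in A$ for the positive lift of $w\in W$. We have $A_J\cap A_K=A_{J\cap K}$ [L], so there is a smallest set $\operatorname{supp}g$ with $g\in A_{\operatorname{supp}g}$.

The group $W$ acts on $\mathbb R^S$, with basis $\alpha_s$ and form $(\alpha_s,\alpha_t)=-2\cos(\pi/m_{st})$. Vectors are compared coordinatewise. We use three standard facts; the first two follow from Perron–Frobenius theory.

* **(C1)** If $K$ is spherical, $y_r\ge0$ for $r\notin K$, and $(y,\alpha_r)\ge0$ for $r\in K$, then $y\ge0$.
* **(C2)** Let $Q$ be irreducible and let $0\ne y\in\mathbb R_{\ge0}^Q$ satisfy $(y,\alpha_r)\ge0$ for all $r\in Q$. Then $Q$ is spherical if one inequality is strict, and affine otherwise.
* **(C3)** If $w$ is shortest in $wW_K$ and $w^{-1}\alpha_s\in\mathbb R^K$, then $w^{-1}\alpha_s=\alpha_r$ for some $r\in K$, and $\mathbf w^{-1}s\mathbf w=r$.

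### 2.2. Retractions

Put $P_J=P\cap A_J$. Let $Z_J$ and $N_J$ be the centraliser and normaliser of $A_J$ **in $P$**.

A word in $S^{\pm1}$ traces a path in the Cayley graph of $W$. Project it to $W_J$ by nearest-point projection and read the resulting word, keeping exponents. This defines a homomorphism $\rho_J:PA_J\to A_J$ that is the identity on $A_J$ [CP]. The projections of $W_Y$ and of $sW_J$, for $s\notin J$, lie in $W_{J\cap Y}$ and $W_{J\cap s^\perp}$. Hence
$$\rho_J(P_Y)\subseteq P_{J\cap Y},\qquad \rho_J(sP_Js^{-1})\subseteq P_{J\cap s^\perp}.$$
Applying these retractions gives:

* **(R1)** If $g\in P$, $J\subseteq Y$ and $g^{-1}A_Jg\subseteq A_Y$, then $g\rho_Y(g)^{-1}\in Z_J$. In particular, a pure element conjugating $A_J$ into itself normalises it, $N_J=Z_JP_J$, and $\rho_T(N_J)\subseteq N_{J\cap T}$.
* **(R2)** If $g\in P$ commutes with $s\notin\operatorname{supp}g$, then $s\in(\operatorname{supp}g)^\perp$.

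### 2.3. Categorical models

Let $\mathcal D$ be a dg-enhanced $\mathbb C$-linear triangulated category with finite-dimensional total Hom spaces and Serre functor $[2]$. Let a fusion category $\mathcal C$ act on it on the right by exact functors. The letter $\lambda$ runs over the simple objects of $\mathcal C$, whose Frobenius–Perron dimensions are $d_\lambda\ge1$. We call $\mathcal D$ a *model* for $(A,S)$ if it has objects $V_s$ with the following properties.

* **(M1)** The $V_s\otimes\lambda$ are the distinct simple objects of a finite-length heart $\mathcal H$ of a bounded t-structure. We say that $V_s\otimes\lambda$ has *colour* $s$. The group $\operatorname{Ext}^1$ vanishes between simples of the same colour.
* **(M2)** Define an additive *class* $[G]\in\mathbb R^S$ by $[V_s\otimes\lambda]=d_\lambda\alpha_s$. The Euler form satisfies $\sum_\lambda d_\lambda\,\chi(G,G'\otimes\lambda)=([G],[G'])$.
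* **(M3)** There is an action of $A$, up to isomorphism of functors and commuting with $\mathcal C$, in which $s$ is the product of the spherical twists in the simples of colour $s$. Thus there are triangles
$$\bigoplus_\lambda\operatorname{Hom}^*(V_s\otimes\lambda,G)\otimes(V_s\otimes\lambda)\longrightarrow G\longrightarrow sG.$$

Models exist by the zigzag construction of [HL, §§4–5]; see also [O2, §2]. We use the following version. Let $\mathcal C$ be the product of $\operatorname{Vec}_{\mathbb Z/2}$, with nontrivial simple $e$, and one Temperley–Lieb–Jones category for each finite label $m\ge3$, with generator $F_m$ of dimension $2\cos(\pi/m)$. Put $D_{st}=0$, $e\otimes F_m$ or $e\oplus e$ according as $m_{st}$ is $2$, $m$ or $\infty$.

Morphisms $V_s\otimes D\to V_t\otimes D'$ are $\operatorname{Hom}_{\mathcal C}(D,D')$ in degrees $0$ and $2$ if $s=t$, and $\operatorname{Hom}_{\mathcal C}(D,D_{st}\otimes D')$ in degree $1$ otherwise. Opposite degree-one maps compose by evaluation. Let $\mathcal D$ be the homotopy category of twisted complexes over this graded category.

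The categorical trace, multiplied by the $\mathbb Z/2$-sign of the label, is nondegenerate and graded symmetric. This gives the Serre functor, and is the only purpose of the factor $\operatorname{Vec}_{\mathbb Z/2}$. For $m_{st}<\infty$, the simples of colours $s,t$ form disjoint $A_{m_{st}-1}$-chains, so the braid relations follow from [ST].

The simples with colours in $J$ generate a model for $A_J$. The opposite of a model is a model, with each $s$ acting by the inverse functor. We use this for dual statements.

In any model, $[gG]=\bar g[G]$, the group $P$ acts trivially on $K_0(\mathcal D)$, and $sV=V[-1]$ for simples $V$ of colour $s$. By (M3),
$$[H^k(sG)]-[H^k(G)]\in\mathbb R\alpha_s.\tag{2.1}$$

A *$K$-object* is an object of $\mathcal H$ whose composition factors have colours in $K$. The *$s$-top* and *$s$-socle* of $M\in\mathcal H$ are its largest quotient and subobject that are $s$-objects. By (M3), $sM\in\mathcal D^{[0,1]}$ and $H^1(sM)$ is the $s$-top of $M$. Dually, $H^{-1}(s^{-1}M)$ is its $s$-socle.

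**Lemma 2.1.** *Let $w\in W$. Then $\mathbf w\mathcal H\subseteq\mathcal D^{[0,1]}$, and $(\mathcal H\cap\mathbf w\mathcal H[1],\ \mathcal H\cap\mathbf w\mathcal H)$ is a torsion pair in $\mathcal H$. For a simple $V$ of colour $s$, the object $\mathbf wV$ lies in $\mathcal H$ if $w\alpha_s>0$, and in $\mathcal H[-1]$ otherwise.*

*Proof.* The first assertion says that $\mathbf w\mathcal H$ is a tilt of $\mathcal H$. This implies the others, the alternative for $\mathbf wV$ being decided by its class. Suppose the lemma holds for $w$, and $ws>w$. The heart $s\mathcal H$ lies in the extension closure of $\mathcal H$ and the $V[-1]$ with $V$ of colour $s$. Since $\mathbf wV\in\mathcal H$, we get $\mathbf ws\mathcal H\subseteq\mathcal D^{[0,1]}$. ∎

Write $t_wM$ for the torsion subobject of $M$. The only cohomology objects of $\mathbf w^{-1}M$ are
$$H^0=\mathbf w^{-1}(M/t_wM),\qquad H^{-1}=\mathbf w^{-1}(t_wM)[-1].$$
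If $w\in W_K$, then $t_wM$ is a $K$-object.

## 3. A convexity theorem

Call $X\ne0$ *admissible* if:

* $\operatorname{Hom}(X,X[k])=0$ for $k<0$;
* $\operatorname{End}X$ has no nonzero nilpotents;
* each $X\otimes\lambda$ is a summand of a direct sum of copies of $X$.

The last property passes to the cohomology objects of $gX$. So if one of them has a simple subobject or quotient of colour $s$, it has every simple of colour $s$ as a subobject or quotient, respectively.

Fix an admissible $X$ and bounds $-\infty\le a\le b$, with $b\in\mathbb Z$. Elements of $A$ are called *chambers*. A chamber $g$ is *good* if $g^{-1}X\in\mathcal D^{[a,b]}$. Put
$$M_g=H^b(g^{-1}X),\qquad L_g=H^a(g^{-1}X),\qquad x(g)=[M_g],$$
with $L_g=0$ if $a=-\infty$. For good $g$:

* $gs^{-1}$ is good if and only if $M_g$ has no $s$-top;
* $g\mathbf w$ is good if and only if $t_wL_g=0$, so $gs$ is good if and only if $L_g$ has no $s$-socle;
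* $M_{g\mathbf w}=\mathbf w^{-1}(M_g/t_wM_g)$.

Write $k\le g$ if $k^{-1}g$ is positive. The upper degree bound persists when a chamber increases, and the lower bound persists when it decreases. So a chamber between two good chambers is good.

**Lemma 3.1.** *Let $g$ be good and $K$ spherical.*

1. *If neither $gs$ nor $gs^{-1}$ is good, then $a=b$, and $M_g$ is the direct sum of a nonzero $s$-object and an object without $s$-top.*
2. *Any two good chambers in $gA_K$ have a good common lower bound in $gA_K$.*
3. *If $a<b$, there is $w\in W_K$ such that $g\mathbf w$ is good and $M_{g\mathbf w}$ has no $s$-top for any $s\in K$.*

*Proof.* (1) Take a surjection $M_g\to V$ with $V$ simple of colour $s$. There is also an inclusion $V\to L_g$. Together they give a map $X\to X[a-b]$ that is nonzero on cohomology after applying $g^{-1}$. Hence $a=b$. This map is not nilpotent, so the surjection splits. Every such surjection splits, which gives the decomposition.

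(2) We first claim that if $M\in\mathcal H$ has nonzero $s$-top, $u$ is positive, and $H^0(u^{-1}M)=0$, then $s\le u$. Induct on the length of $u$. Write $u=\mathbf wu'$ with $w$ as long as possible, and put $M'=H^0(\mathbf w^{-1}M)$.

Suppose $M'$ has a simple quotient $V$, of colour $r$. Induction gives $r\le u'$. The nonzero map $M\to\mathbf wV$ forces $\mathbf wV\in\mathcal H$, so $wr>w$. This contradicts the choice of $w$. Thus $M'=0$ and $M=t_wM$. Its quotients of colour $s$ are torsion too, so $w^{-1}\alpha_s<0$. This proves the claim.

By Garside theory, write the two chambers as $ku_1,ku_2$, with $u_1,u_2\in A_K$ positive and without a nontrivial common left divisor. If $k^{-1}X$ had top degree greater than $b$, the claim applied to its top cohomology would give a common divisor. So $k$ is good.

(3) Take $w\in W_K$ of maximal length with $g\mathbf w$ good. If $M_{g\mathbf w}$ had a simple quotient $V$ of colour $s\in K$, the nonzero map $M_g\to\mathbf wV$ would give $ws>w$. By (1), $g\mathbf ws$ would be good, a contradiction. ∎

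### 3.1. Heights

Let $\mathcal G=\mathcal G^{[a,b]}$ be the graph whose vertices are the cosets $gA_K$ with $g$ good and $K$ spherical. Its edges are the inclusions $gA_K\subset gA_{K\cup\{s\}}$.

For $\xi=gA_K$, let $p(\xi)$ be the vector that agrees with $x(g)$ outside $K$ and is orthogonal to $\mathbb R^K$. It is well defined by (2.1) and nonnegative by (C1). Orthogonality gives
$$K\subseteq\operatorname{supp}p(\xi)\cup(\operatorname{supp}p(\xi))^\perp.\tag{3.1}$$
The *height* $\operatorname{ht}(\xi)$ is the sum of the coordinates of $p(\xi)$. It takes only finitely many values below any bound.

By (C1), adjacent vertices have coordinatewise comparable vectors $p$. In particular, adjacent vertices of equal height have the same vector. For $\xi=gA_K$ and $p=p(\xi)$, the strictly lower neighbours are of two kinds.

* The cosets $gA_{K\cup\{t\}}$ with $t\in K^+:=\{t:(p,\alpha_t)>0\}$. The whole set $K\cup K^+$ is spherical: apply (C2) to the restriction of $p$ to each component meeting $K^+$.
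* The *negative facets*. A *facet* of colour $s\in K$ is a coset $u=kA_{K\setminus s}\subset\xi$. Put $\varepsilon(u)=x_s(k)-p_s$. The facet is negative if $u\in\mathcal G$ and $\varepsilon(u)<0$.

In both cases the generator added or removed belongs to $\operatorname{supp}p$.

**Theorem 3.2.** *Suppose $\mathcal G\ne\emptyset$.*

1. *Every nonempty sublevel $\{\operatorname{ht}\le c\}$ is connected.*
2. *A vertex without a lower neighbour minimises the height.*
3. *The minimum height is the same in $\mathcal G^{[a,b]}$ and $\mathcal G^{[-\infty,b]}$. If it is zero and $a<b$, some chamber is good for $[a,b-1]$.*

### 3.2. Inside a spherical coset

Fix a vertex $\xi$ of type $K$. Call two facets *adjacent* if they share a good chamber. Let $\varpi_s$ be the basis of $\mathbb R^K$ dual to the $\alpha_s$, and let $C$ be the closed cone it spans. For $\theta\in\mathbb R^K$, let $w_\theta\in W_K$ be the shortest element with $\theta\in w_\theta C$.

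For good $g\in\xi$, define a convex function on $\mathbb R^K$ by
$$f_g(\theta)=\max\{(\theta,[M_g/F]):F\subseteq M_g\text{ is a }K\text{-object}\}.$$
If $\theta\in wC$, then $\theta$ is nonpositive on the torsion $K$-objects for $w$ and nonnegative on the torsion-free ones. So the maximum is attained at $F=t_wM_g$, and
$$f_g(\theta)=(w^{-1}\theta,x(g\mathbf w))\quad(\theta\in wC),\qquad f_g(w\varpi_s)=\varepsilon(g\mathbf wA_{K\setminus s}).\tag{3.2}$$
We label the ray through $w\varpi_s$ by the facet $g\mathbf wA_{K\setminus s}$, and call this labelled Coxeter fan the *apartment* of $g$.

If $g$ and $gs$ are good, (3.2) gives
$$f_{gs}(s\theta)=f_g(\theta)\qquad\text{when }(\theta,\alpha_s)\le0,\tag{3.3}$$
and corresponding rays in these half-apartments have the same labels.

If $M_g$ has no $s$-top, we also have the *folding inequality*
$$f_g(s\theta)\le f_g(\theta)\qquad\text{when }(\theta,\alpha_s)\le0.\tag{3.4}$$
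To see this, let $G=M_g/F$ have $s$-socle of class $c\alpha_s$. Since $G$ has no $s$-top, (M2) and Serre duality give $([G],\alpha_s)\le c$. Hence $(s\theta,[G])\le(\theta,[G]-c\alpha_s)\le f_g(\theta)$.

Let $\theta_g$ be the unique minimiser of $f_g(\theta)+\frac12|\theta|^2$. If $f_g$ takes a negative value, then $f_g(\theta_g)<0$.

**Lemma 3.3.** *If $(\theta_g,\alpha_s)<0$, where $s\in K$, then $gs^{-1}$ is not good, $gs$ is good, and $\theta_{gs}=s\theta_g$. Consequently $g\mathbf w_{\theta_g}$ is always good.*

*Proof.* Suppose $M_g=M'\oplus M''$, where $M'$ has no $s$-top and $M''$ is a possibly zero $s$-object. On the half-space $(\theta,\alpha_s)\le0$, the function $f_g$ agrees with the corresponding function for $M'$. By convexity and (3.4) for $M'$, the point $\theta'=(\theta_g+s\theta_g)/2$ has $f_g(\theta')\le f_g(\theta_g)$. But $|\theta'|<|\theta_g|$, a contradiction.

So $M_g$ has no such decomposition. Thus $gs^{-1}$ is not good, and $gs$ is good by Lemma 3.1(1). By (3.3), $s\theta_g$ is a local, hence global, minimiser for $gs$. The last assertion follows by induction on the length of $w_{\theta_g}$. ∎

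**Lemma 3.4.** *Any two negative facets of $\xi$ are joined by a chain of adjacent negative facets. If $\xi$ has a negative facet in $\mathcal G^{[-\infty,b]}$, it has one in $\mathcal G^{[a,b]}$.*

*Proof.* The chamber $g\mathbf w_\theta$ is good exactly when $(\theta,[F])\ge0$ for every $K$-object $F\subseteq L_g$. Indeed, put $w=w_\theta$. If $t_wL_g=0$, these inequalities hold. Otherwise $\mathbf w^{-1}(t_wL_g)[-1]$ has a composition factor of a colour $r$ with $w\alpha_r<0$. Minimality of $w$ gives $(w^{-1}\theta,\alpha_r)>0$, and so $(\theta,[t_wL_g])<0$.

It follows that
$$U_g=\{\theta:f_g(\theta)<0\text{ and }g\mathbf w_\theta\text{ is good}\}$$
is convex. By Lemma 3.3 it contains $\theta_g$ whenever $f_g$ takes a negative value.

For $\theta\in U_g$, consider the smallest cone of the fan containing $\theta$. Its labels all contain the good chamber $g\mathbf w_\theta$, and at least one is negative. Following segments in $U_g$ therefore joins all the negative facets obtained in this way.

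Suppose $k$ and $ks$ are good and $U_{ks}\ne\emptyset$. Put $\theta=\theta_{ks}$. Lemma 3.3 gives $(\theta,\alpha_s)\ge0$, so $k\le k\mathbf w_{s\theta}\le ks\mathbf w_\theta$. By (3.3), $s\theta\in U_k$, and its cone has the same labels as that of $\theta$.

A negative facet $gA_{K\setminus s}$, with $g$ good, gives $\varpi_s\in U_g$. Given two such facets, descend step by step to a good common lower bound of their chambers. This joins them.

For the second assertion, take a chamber of the given facet that is good for $[-\infty,b]$, and a chamber of $\xi$ that is good for $[a,b]$. Their common lower bound $k$ from Lemma 3.1(2) is good for $[a,b]$. The descent just described, with $a=-\infty$, shows that $f_k$ takes a negative value. So $U_k\ne\emptyset$. ∎

**Lemma 3.5.** *If $\xi$ has a negative facet, then every facet $u\in\mathcal G$ with $\varepsilon(u)=0$ itself has a negative facet.*

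*Proof.* By Lemma 3.4 we may take $a=-\infty$. Induct on $|K|$. Call a facet *exposed* if it shares a good chamber with a negative facet of $\xi$. Since $\varepsilon(u)=0$ implies $p(u)=p(\xi)$, we must show that all facets in $\mathcal G$ with $\varepsilon\le0$ are exposed.

*Exposure passes between adjacent facets $u,u'$ with $\varepsilon\le0$.* This is clear if either is negative. Otherwise apply the induction hypothesis to the exposed facet $u$ and its facet $u\cap u'$. Consequently exposure propagates along piecewise linear paths in $\{f_g\le0\}\setminus\{0\}$.

*Facets of an isolated colour.* Let $u=gA_{K\setminus s}$, where $g$ is good, $\varepsilon(u)=0$, and $s$ commutes with $K\setminus s$. Let $v$ be a negative facet, containing a good chamber $k$. If $v$ has another colour, some $ks^n$ lies in $u\cap v$. It is good by (2.1), so $u$ is exposed.

If $v$ has colour $s$, it contains some $gs^n$, again good by (2.1). Put $y_j=\varepsilon(gs^jA_{K\setminus s})$. Whenever $gs^j$ is good, convexity gives $y_j+y_{j+1}\ge0$, and (3.4) gives $y_{j+1}\le y_{j+2}\le\cdots$. Hence $y_0+y_n\ge0$, a contradiction. This settles isolated colours, including the case $|K|=1$.

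*The general case.* Choose a good $g_0$ below a good chamber of $u$ and a good chamber of a negative facet. As in Lemma 3.4, $f_{g_0}$ takes a negative value. We show by induction along chambers $g\ge g_0$ of $\xi$ that every label with $\varepsilon\le0$ in the apartment of $g$ is exposed. For $g_0$, join its ray to the open set $\{f_{g_0}<0\}$ by a segment avoiding $0$.

Let $g=ks$ with $k\ge g_0$, and let $\theta$ span a ray of the apartment with $f_g(\theta)\le0$. If $(\theta,\alpha_s)\ge0$, its label occurs in the apartment of $k$. Otherwise the label of $s\theta$ does, and $f_g\le0$ on $[\theta,s\theta]$ by (3.4). This suffices unless the segment passes through $0$.

In that case $\theta\in\mathbb R\alpha_s$ and $f_g(\pm\alpha_s)\le0$. So $(\alpha_s,[F])=0$ for every $K$-object $F\subseteq M_g$. A composition series shows that no such $F$ has a factor of colour $s$, that is, $(\varpi_s,[F])=0$. Thus $f_g$ is linear on the span of $\alpha_s$ and $\varpi_s$. If this is a plane, go around $0$ in a half-plane where $f_g\le0$. If it is a line, then $s$ is isolated and the label has colour $s$, a case already treated. ∎

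### 3.3. Proof of Theorem 3.2

*The lower neighbours of $\xi$ lie in one component of $\{\operatorname{ht}<\operatorname{ht}\xi\}$.* For good $g\in\xi$, put $K^-(g)=\{s\in K:x_s(g)<p_s\}$. If
$$K\setminus K^-(g)\subseteq K'\subseteq K\cup K^+,\qquad K'\ne K,$$
then $p-p(gA_{K'})$ is nonzero, and nonnegative by (C1). These cosets form a cube with one vertex removed, which is connected. Lemma 3.4 connects the cubes for different $g$.

*This component is the same for adjacent vertices $\xi\subset\xi'$ of equal height.* Let their types be $K$ and $K\cup\{r\}$. A lower neighbour $gA_{K'}$ of $\xi$ is adjacent to the lower neighbour $gA_{K'\cup\{r\}}$ of $\xi'$. Conversely, if $\xi'$ has a lower neighbour then so does $\xi$, by Lemma 3.5 and because they have the same $K^+$.

Now take a path whose maximum height exceeds the heights of its endpoints. By these two facts, each maximal run at that height can be replaced by a strictly lower path. After finitely many repetitions, the path is nowhere higher than its higher endpoint.

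For (1) it remains to connect any two good chambers. A path in the Cayley graph gives a path in some $\mathcal G^{[a',b']}$ with $a'\le a$ and $b'\ge b$, where $a'$ is finite if $a$ is. If $b'>b$, its endpoints have height zero there, so we may assume the whole path does. At a vertex of type $K$ and height zero, the top cohomology is a $K$-object. By Lemma 3.1(3), it vanishes at some good chamber of that vertex. So the path lies in $\mathcal G^{[a',b'-1]}$. Repeat until $b'=b$, and then dually raise $a'$ to $a$.

For (2), suppose some vertex is lower than $\xi$. Join them within $\{\operatorname{ht}\le\operatorname{ht}\xi\}$. The initial run of constant height ends at a vertex with a lower neighbour, so $\xi$ has one.

Finally, (3) follows from (2), Lemma 3.4 and Lemma 3.1(3). ∎

## 4. Ribbons

For $J\neq\emptyset$, the object $V_J=\bigoplus_{s\in J,\lambda}V_s\otimes\lambda$ is admissible.

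**Lemma 4.1.** *In any model, $g\mathcal H=\mathcal H$ implies $g=1$. Moreover, $g^{-1}sg=t\in S$ if and only if $g^{-1}V_s$ is a shift of a simple of colour $t$.*

*Proof.* Take $X=V_S$ and $a=b=0$. The good chambers are those preserving $\mathcal H$, so $g$ and $gs$ are never both good. By Lemma 3.1(2), each vertex of $\mathcal G$ contains exactly one good chamber. Since $\mathcal G$ is connected, there is only one good chamber.

If $g^{-1}sg=t$, then $G=g^{-1}V_s$ satisfies $tG=G[-1]$. By (2.1), all its cohomology objects are $t$-objects. Since $G$ is indecomposable, they involve only one simple. Having no negative self-extensions, $G$ is then a shift of that simple.

Conversely, if $g^{-1}V_s$ is a shift of a simple of colour $t$, the objects $g^{-1}V_s\otimes\lambda$ are, up to shift, distinct indecomposable $t$-objects. So they are all the simples of colour $t$. Thus $g^{-1}sg$ and $t$ act by the same twists, and are equal. ∎

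**Lemma 4.2.** *Let $a=b=0$, and suppose every summand of $X$ has nonnegative class. If $g$ is good and $K\subseteq S$ is arbitrary, then $gA_K$ contains a good $k$ with $\bar k$ shortest in $\bar gW_K$.*

*Proof.* Suppose $\bar g\alpha_s<0$ with $s\in K$. Then no simple of colour $s$ is a summand of $g^{-1}X$. By Lemma 3.1(1), $gs$ or $gs^{-1}$ is good. Induct on the length of $\bar g$. ∎

**Proof of Theorem B.** (1) We use the known case where $S$ is spherical [P, G1]. The case $J=\emptyset$ is trivial. Put $J'=g^{-1}Jg$. By Lemma 4.1, each $g^{-1}V_s$ with $s\in J$ is a shifted simple. The shift is constant on components of $J$, since morphisms between distinct simples have degree one.

*Suppose $J$ is spherical.* For a component $Q$ of $J$, Lemmas 2.1 and 4.1 give $\Delta_QV_Q=V_Q[-1]$. Multiplying $g$ on the left by such moves, we may assume $g^{-1}V_J=V_{J'}$.

Take $X=V_J$ and $a=b=0$. The vertices $A_J$ and $gA_{J'}$ have height zero, so they are joined by a path of height zero. In each vertex $kA_K$ of this path, choose $k$ as in Lemma 4.2. For $s\in J$, the object $k^{-1}V_s$ is a $K$-object, and its class is a simple root by (C3). So it is simple, and $k^{-1}Jk\subseteq K$ by Lemma 4.1.

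Put $1$ at the start and $g$ at the end of this sequence of chambers. Consecutive terms $k,k'$ lie in a common spherical coset, of type $K$ say, and both conjugate $J$ into $K$. By the spherical case, $k^{-1}k'$ is a $k^{-1}Jk$-ribbon. Hence $g$ is a $J$-ribbon.

*Suppose $J$ has a nonspherical component $Q$.* Put $Q'=g^{-1}Qg$, so that $g^{-1}V_Q=V_{Q'}[n]$. Take $X=V_Q$ and $a=b=0$. Descend from the vertex $\{1\}$ to a minimiser $\xi=kA_K$. Only generators in $\operatorname{supp}p$ are added or removed, so $\xi\subseteq A_Q$.

The summands of $k^{-1}V_Q$ have nonnegative classes spanning $\mathbb R^Q$. Hence $\operatorname{supp}p(\xi)$ contains $Q\setminus K\ne\emptyset$, and it equals $Q$ by (3.1). In particular the minimum height is positive. By Theorem 3.2(3), no chamber puts $V_Q$ in degrees $\le-1$. The same holds for $V_{Q'}$, so $n=0$.

The minimisers form a connected graph, so they all have the same vector $p$. By (3.1), they all lie in $A_Q\times A_{Q^\perp}$. If $\xi'\subseteq A_{Q'}$ is the analogous minimiser for $V_{Q'}$, then $g\xi'$ is a minimiser for $V_Q$. Therefore $Q'=Q$ and $g\in A_Q\times A_{Q^\perp}$.

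The first factor of $g$ preserves the heart of the model for $A_Q$, so it is trivial. Thus $g\in A_{Q^\perp}$. By induction on $|S|$, it is a $(J\setminus Q)$-ribbon there, and hence a $J$-ribbon.

(2) Let $w$ be shortest in $\bar gW_Y$. By (C3), $J'=\mathbf w^{-1}J\mathbf w\subseteq Y$. Write $g=\mathbf wqy$ with $q\in P$ and $y\in A_Y$. By (R1), $z=q\rho_Y(q)^{-1}$ centralises $J'$. Take $r=\mathbf wz$ and $h=\rho_Y(q)y$, and apply (1). ∎

## 5. Rigidity of complete graphs

**Lemma 5.1.** *Let $u=gsg^{-1}$ and $v=hth^{-1}$ be reflections satisfying the braid relation of length $m\ge2$, and suppose $\bar u\bar v$ has order $m$. Put $E=gV_s$ and $F=hV_t$. Then $\bigoplus_\lambda\operatorname{Hom}^*(E,F\otimes\lambda)$ has dimension at most one, and $|([E],[F])|=2\cos(\pi/m)$.*

*Proof.* We may assume $g=1$. The quantity
$$\delta(E,F)=\sum_\lambda d_\lambda\dim\operatorname{Hom}^*(E,F\otimes\lambda)$$
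is $A$-invariant, and symmetric by duality and adjunction. Define
$$r_0=u,\quad r_1=v,\quad r_{k+1}=r_k^{-1}r_{k-1}r_k,\qquad G_0=E,\quad G_1=F,\quad G_{k+1}=r_k^{-1}G_{k-1}.$$
The braid relation gives $r_m=s$. Since $r_kG_k=G_k[-1]$, the number $\delta=\delta(G_k,G_{k+1})$ is independent of $k$.

Let $\nu_k=\sum_n\sum_{r\ne s}[H^nG_k]_r$. Then $\nu_0=\nu_m=0$ by Lemma 4.1, and $\nu_1>0$ since $\bar v\ne\bar u$. The cone of $G_{k+1}\to G_{k-1}$ is a sum of shifts of objects $G_k\otimes\lambda$, of total weight $\delta$. Hence
$$\delta\nu_k\le\nu_{k-1}+\nu_{k+1}.$$
Multiply by $\sin(k\pi/m)$ and sum over $0<k<m$. This gives $\delta\le2\cos(\pi/m)<2$, which proves the dimension bound.

By (M2) we now have $\delta=|([E],[F])|$. Since $\bar u\bar v$ has order $m$, the number $\delta^2$ is a Galois conjugate of $4\cos^2(\pi/m)$. But $\delta$ is zero or a Frobenius–Perron dimension, so it dominates its Galois conjugates. Thus $\delta=2\cos(\pi/m)$. ∎

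Let $\varphi$ be pure, with $\varphi(s)=g_ssg_s^{-1}$ and $g_s\in P$. Let $J$ span a complete subgraph of $\Gamma$, and let $E_s$ be an even shift of $g_sV_s$ for $s\in J$.

By Lemma 5.1 and adjunction, for $s\ne t$ the spaces $\operatorname{Hom}^*(E_s\otimes\lambda,E_t\otimes\lambda')$ lie in a single degree, depending only on $s,t$. Since $P$ acts trivially on $K_0(\mathcal D)$, they have the same dimensions as for the $V_s$. On Dynkin edges their degree is $1+\mu_{st}$, where $\mu_{st}=-\mu_{ts}$ is even.

Call the family *normalised* if every $\mu_{st}=0$. This can be arranged by even shifts exactly when $\mu$ sums to zero around every closed Dynkin walk. In particular it can be arranged for spherical $J$, whose Dynkin graph is a forest.

**Proposition 5.2.** *Suppose the family is normalised, and either $J$ is spherical or $J=S$ is irreducible. Then $\varphi$ agrees on $J$ with conjugation by an element of $P$.*

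*Proof.* The object $X=\bigoplus_{s\in J,\lambda}E_s\otimes\lambda$ is admissible. Its summands generate a model for $A_J$, acting through $\varphi$, with heart $\mathcal H_E$. If $J$ is spherical, then $\varphi(\Delta_J)^{-1}X=X[1]$.

It suffices to find $g$ with $g^{-1}X\in\mathcal H[n]$. Indeed, for spherical $J$ a power of $\varphi(\Delta_J)$ makes $n=0$. Otherwise $n$ is even, since no element of $W$ makes every simple root negative, and we absorb $n$ into the shifts. Lemma 4.2 with $K=S$ then lets us take $g\in P$. Now $g^{-1}E_s\in\mathcal H$ has class $\alpha_s$, so it is simple, and $g^{-1}\varphi(s)g=s$ by Lemma 4.1.

**Case 1: $J$ is spherical.** Choose $g^{-1}X\in\mathcal D^{[a,b]}$ with $b-a$ minimal. The chamber $\varphi(\Delta_J)g$ has height zero in $\mathcal G^{[-\infty,b]}$. Theorem 3.2(3) forces $a=b$.

**Case 2: $J=S$ is affine.** Pick $v\in S$ and put $K=S\setminus v$. By Case 1 we may assume that $\varphi$ fixes $K$. Choose $g\in A_K$ and $g^{-1}X\in\mathcal D^{[a,b]}$ with $b-a$ minimal, and suppose $a<b$. By Lemma 3.1(3) and its dual, the colour $v$ occurs in degrees $a$ and $b$. By (2.1), this holds at every chamber of $A_K$.

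Apply Lemma 3.1(3), with bounds $[-\infty,b]$, to a positive chamber $g\Delta_K^n$. We obtain a positive $g_1\in A_K$ such that $g_1^{-1}X$ has top degree $b$, and its top cohomology has simple quotients only of colour $v$. Dually, there is $g_2\in A_K$ with $g_2^{-1}$ positive such that $g_2^{-1}X$ has bottom degree $a$, with socle of colour $v$. So there is a nonzero map
$$g_1^{-1}X\longrightarrow g_2^{-1}X[a-b].$$
But $\varphi$ fixes $g_1$ and $g_2$. With respect to $\mathcal H_E$, Lemma 2.1 therefore puts $g_1^{-1}X$ in degrees $\le0$ and $g_2^{-1}X$ in degrees $\ge0$. This is a contradiction.

**Case 3: $J=S$ is neither spherical nor affine.** Choose $g^{-1}X\in\mathcal D^{[a,b]}$ with $b-a$ minimal, and suppose $a<b$. By Theorem 3.2(3), the minimum height is positive.

*The vector $p$ at a minimiser has full support.* For $\xi=gA_K\in\mathcal G^{[-\infty,b]}$, put $\Lambda_X(\xi)=\bar g\,\mathbb R^{\operatorname{supp}p(\xi)}$. This is well defined by (3.1), and can only shrink along edges that do not increase the height. By Theorem 3.2, it has a common value $\Lambda_X\ne0$ at all minimisers, and $\Lambda_X\subseteq\Lambda_X(\xi)$ for all $\xi$.

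Let $X'=\varphi(s)^{-1}X$. It is an iterated extension of summands of $X$ and $X[1]$. So, for $[-\infty,b]$, every chamber good for $X$ is good for $X'$, and in degree $b$ the object $X'$ involves only colours that $X$ involves. At a minimiser $\xi$ for $X$, we obtain
$$\bar s\Lambda_X=\Lambda_{X'}\subseteq\Lambda_{X'}(\xi)\subseteq\Lambda_X(\xi)=\Lambda_X.$$
Thus $\mathbb R^{\operatorname{supp}p}$ is $W$-invariant, and $\operatorname{supp}p=S$ by irreducibility.

*The contradiction.* Take a minimiser $\xi$ in $\mathcal G^{[a,b]}$. Then $(p,\alpha_s)\le0$ for all $s$. By (C2), the set $K=\{s:(p,\alpha_s)=0\}$ is proper. It is spherical, again by (C2), because each of its components has a Dynkin neighbour at which $p$ is positive. Enlarge $\xi$ to have type $K$; this does not change $p$.

By the dual of Lemma 3.1(3), choose a good $g\in\xi$ such that $L=L_g$ has no $s$-socle for any $s\in K$. Put $M=M_g$. Minimality of $b-a$ gives $L\ne0$, so
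$$(p,[L])<0.$$

The truncation triangles of $g^{-1}X$ give an injection
$$\operatorname{Ext}^1(M,L)\hookrightarrow\operatorname{Hom}(X,X[a-b+1]).$$
When $b-a=1$, its image consists of maps of square zero. So admissibility gives $\operatorname{Ext}^1(M,L)=0$. For a $K$-object $F\subseteq M$ we have $\operatorname{Hom}(F,L)=0$, and hence $\operatorname{Ext}^1(M/F,L)=0$. The same holds with $L\otimes\lambda$ in place of $L$. By (M2), $([M/F],[L])\ge0$.

Since $\xi$ has no negative facet, $f_g\ge0$. By convex separation, some convex combination of the classes $[M/F]$ is orthogonal to $\mathbb R^K$. That combination equals $p$. Hence $(p,[L])\ge0$, a contradiction. ∎

This proves Theorem C(1). A pure automorphism preserves each irreducible factor of $A$, so Theorem C(2) follows from the next lemma.

**Lemma 5.3.** *If $\Gamma$ is complete, then $\mu$ sums to zero around every closed Dynkin walk.*

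*Proof. Reduction to labels $2$ and $3$.* In the explicit model, the groups $\operatorname{Ext}^1$ between simples have dimension at most one. The individual spherical twists make $\mathcal D$ a model, with trivial $\mathcal C$, for an Artin group $\widetilde A$ with labels $2,3$. By Lemma 4.1, $A$ embeds in $\widetilde A$, and pure elements remain pure.

By Theorem C(1), some $g_{st}\in P$ induces $\varphi$ on $\{s,t\}$. By Lemma 4.1 and comparison in $K_0(\mathcal D)$, it sends each $V_s\otimes\lambda$ and $V_t\otimes\lambda$ to a shift of $E_s\otimes\lambda$ and $E_t\otimes\lambda$. So the twists in the $E_s\otimes\lambda$ define an endomorphism of $\widetilde A$ that is a pure conjugation on each pair of generators.

Every Dynkin walk lifts to the finite Dynkin graph of $\widetilde A$, so a multiple of any closed walk lifts to a closed walk. It therefore suffices to treat labels $2,3$, trivial $\mathcal C$, and an endomorphism $\varphi$ with such conjugators $g_{st}$.

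*Linking numbers.* Let $\bar R$ be the set of reflections of $W$, on which $W$ acts by conjugation. There is a cocycle $\ell:A\to\mathbb Z[\bar R]$ with $\ell(s)=\bar s$ and $\ell(gh)=\ell(g)+\bar g\ell(h)$. Its value on $\Delta_Q$ is the sum of the reflections of $W_Q$. We claim that
$$g^{-1}sg=t\quad\Longrightarrow\quad gV_t=V_s[-\ell(g)_s].$$
This holds for moves and is preserved by products, so it follows from Theorem B.

Hence $g_sV_s[\ell(g_s)_s]$ does not depend on the choice of $g_s$. Sums of $\mu$ around closed walks do not depend on shifts, so we may take this object as $E_s$. Then $\mu_{st}=v_s-v_t$, where $v=\ell(g_{st})$.

The cocycle $c(g)=\ell(\varphi(g))-\ell(g)$ equals $v-\bar gv$ on $A_{\{s,t\}}$. It vanishes on squares of generators, so it descends to $W$. If $m_{st}=3$, then $st$ conjugates $s$ to $t$, and $c(st)_t=-\mu_{st}$. Multiplying such elements around a cycle based at $s$ gives $u\in W$ centralising $\bar s$, with $c(u)_s=-\sum\mu$.

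It suffices to treat chordless cycles, which have affine type $\widetilde A$. There, a power $\tau=u^n$ is a translation, and $c(\tau)_s=n\,c(u)_s$. For any translation $\tau'$ of this subgroup, the identity $c(\tau\tau')=c(\tau'\tau)$ gives
$$c(\tau)_s=c(\tau)_{\tau'^{-1}\bar s\tau'}.$$
There are infinitely many such conjugates of $\bar s$, whereas $c(\tau)$ has finite support. So $c(\tau)_s=0$. ∎

## 6. Pure automorphisms are products of twists

A *cell* is a vertex or an edge of $\Gamma$. For $Y\subseteq S$, let $\mathcal A(S,Y)$ be the group of automorphisms $\varphi$ such that $\varphi(A_Y)=A_Y$ and $\varphi$ agrees on each cell $n$ with conjugation by some $g_n\in P_Y$. These groups increase with $Y$. By Theorem C(1), $\mathcal A(S,S)$ is the group of all pure automorphisms. Applying $\rho_D$ to the conjugators shows that, for $\varphi\in\mathcal A(S,Y)$,
$$\varphi(A_D)=A_D\quad\Longrightarrow\quad\varphi|_{A_D}\in\mathcal A(D,Y\cap D).\tag{6.1}$$

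A *tree decomposition* of $\Gamma$ is a finite tree $\Theta$ with *bags* $\Omega_i\subseteq S$ at its vertices, such that every cell lies in a bag and the bags containing any given generator form a subtree. It presents $A$ as a tree of groups. For an edge $e=ij$, put $\Omega_e=\Omega_i\cap\Omega_j$.

A *tree automorphism* in $\mathcal A(S,Y)$ is one that agrees on each bag of some tree decomposition with conjugation by an element of $P_Y$. Its inverse is a tree automorphism for the same decomposition.

Theorem C(3) follows from the next two propositions, since the automorphisms with $\varphi(S)\sim S$ form a group.

**Proposition 6.1.** *The group $\mathcal A(S,Y)$ is generated by its tree automorphisms.*

**Proposition 6.2.** *Every tree automorphism satisfies $\varphi(S)\sim S$.*

### 6.1. Supports

**Lemma 6.3.**

1. *If $h\in N_J$ and $q\in P_J$, then $\operatorname{supp}h$ and $\operatorname{supp}(hq)$ have the same components not contained in $J$.*
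2. *Let $T$ be irreducible and $y\in T$. Every $h\in P_T\cap N_{T\setminus y}$ is the product of a pure central element of $A_T$ and an element of $P_{T\setminus y}$.*
3. *Let $T=J\cup J'$ be irreducible, with $J,J'$ proper subsets. If $h\in P_T\cap N_J\cap N_{J'}$, then $h\in N_{T\setminus y}$ for some $y\in T$.*

*Proof.* (1) Write $h=z\rho_J(h)$ with $z\in Z_J$. Then $\operatorname{supp}h=\operatorname{supp}z\cup\operatorname{supp}\rho_J(h)$, and $J\setminus\operatorname{supp}z$ commutes with $\operatorname{supp}z$ by (R2). So the components in question depend only on $z$, which is the same for $hq$.

(2) By (R1) we may assume that $h$ centralises $T\setminus y$, so it is a ribbon in $A_T$. A move from a set $T\setminus y'$ either lies in $A_{T\setminus y'}$ or equals $\Delta_T^{\pm1}$. Thus $h=u\Delta_T^k$ with $u\in A_{T\setminus y}$, where the second factor is absent if $T$ is not spherical. Purity forces $k$ to be even and $u$ to be pure.

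(3) Choose a component $J_1$ of $J$ not contained in $J'$, and a Dynkin neighbour $y'\in T\setminus J_1$ of $J_1$. Then $y'\in J'\setminus J$. Put $T_1=J_1\cup\{y'\}$.

The element $\rho_{T_1}(h)$ acts on $A_{J_1}$ as $h$ does, and it normalises $A_{J'\cap T_1}$. By (2), modulo the centre of $A_{T_1}$ it equals some $q\in P_{J_1}$. Let $Q$ be the component of $J'\cap T_1$ containing $y'$. Write $q=z\rho_Q(q)$ with $z\in Z_Q$. Since $y'\notin\operatorname{supp}z$ and $Q$ is irreducible, (R2) gives $\operatorname{supp}z\subseteq Q^\perp$.

As $Q\ne T_1$, it has a Dynkin neighbour $y\in T_1\setminus Q$. Then $y\in J_1\setminus J'$ and $y\notin\operatorname{supp}q$. So $h$ normalises $A_{J_1\setminus y}$. It also normalises $A_{J\setminus J_1}$ and $A_{J'}$, and these three groups generate $A_{T\setminus y}$. ∎

### 6.2. Proof of Proposition 6.1

We induct on $|Y|$, simultaneously for all Artin systems. The case $Y=\emptyset$ is trivial.

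**Step 1: an extension property.** *Suppose the proposition holds for sets of size $|Y|$. If $\varphi\in\mathcal A(S,Y)$ preserves $A_D$, then some $\chi\in\mathcal A(S,Y\cap D)$ agrees with $\varphi$ on $A_D$.*

Add a generator $o$, with label $2$ to $D$ and $\infty$ to $S\setminus D$. By (6.1), setting $\varphi(o)=o$ gives an element of $\mathcal A(S\cup\{o\},Y)$. Write it as a product of tree automorphisms. Conjugations by $P_Y$ form a normal subgroup, so we may arrange that every factor fixes $o$. It suffices to show that each such factor $\psi$ preserves $A_D$ and has an extension $\chi$ as claimed.

The bags containing $o$ form a subtree $\Theta_o$. Their conjugators lie in $P_{Y\cap D}$ by (R2). Their union is $S'\cup\{o\}$ for some $S'$ with $D\subseteq S'\subseteq S$. So $\psi$ maps $A_D$ and $A_{S'}$ into themselves, and so does $\psi^{-1}$.

Delete $o$ from the bags. On each bag, let $\chi$ be conjugation by the conjugator of the nearest vertex of $\Theta_o$. Then $\chi$ is the automorphism $\psi$ on $A_{S'}$, and is conjugation by an element of $A_{S'}$ on each remaining branch. So it is an automorphism of $A$, and it has the required properties.

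**Step 2: $Y$ does not span a complete graph.** Choose nonadjacent $y,y'\in Y$. Let $\Gamma^+$ be a minimal chordal graph on $S$ that contains $\Gamma$ and omits the edge $yy'$. One exists because a complete graph minus an edge is chordal.

We use two classical facts [Ga]. The maximal cliques of a chordal graph are the bags of a tree decomposition, and the intersection graph of finitely many subtrees of a tree is chordal.

Let $\Theta$ be such a decomposition for $\Gamma^+$. Let $\mathcal T$ and $\bar{\mathcal T}=\mathcal T/P$ be the Bass–Serre trees for $A$ and $W$. Both contain $\Theta$ as a fundamental domain. Given $\varphi\in\mathcal A(S,Y)$, let $\mathcal T_s$ be the fixed subtree of $\varphi(s)$.

The intersection graph of the $\mathcal T_s$ is chordal and contains $\Gamma$. If $\mathcal T_s$ meets $\mathcal T_t$, then $\bar s,\bar t$ have a common fixed vertex in $\bar{\mathcal T}$. By Helly's property they have one in $\Theta$, so $s,t$ lie in a common bag. By minimality, the intersection graph is exactly $\Gamma^+$.

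The subtree $A_Y\Theta$ meets every $\mathcal T_s$. By Helly's property, $\varphi(A_{\Omega_i})$ fixes a vertex of $A_Y\Theta$. This vertex lies over $i$, the only vertex of $\bar{\mathcal T}$ fixed by $W_{\Omega_i}$. Since $W_Y\cap W_{\Omega_i}=W_{Y\cap\Omega_i}$, it equals $g_i\cdot i$ for some $g_i\in P_Y$.

For an edge $e=ij$, the group $\varphi(A_{\Omega_e})$ fixes the segment from $g_i\cdot i$ to $g_j\cdot j$. This segment contains an edge over $e$, which likewise equals $g_e\cdot e$ with $g_e\in P_Y$.

So $\varphi_c=\operatorname{ad}(g_c)^{-1}\varphi$ maps $A_{\Omega_c}$ into itself for each vertex or edge $c$ of $\Theta$. The same argument applies to $\varphi^{-1}$, so (R1) shows that these restrictions are automorphisms. If $e$ is incident to $i$, then on $A_{\Omega_e}$ we have
$$\varphi_i=\operatorname{ad}(k_{ie})\varphi_e,\qquad k_{ie}=\rho_{\Omega_i}(g_i^{-1}g_e)\in P_{Y\cap\Omega_i}.$$

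Choose an edge $e_0$ separating the bags containing $y$ from those containing $y'$. It gives a splitting $A=A_{S_1}*_{A_D}A_{S_2}$ in which neither $S_1$ nor $S_2$ contains $Y$. Working outward from $h_{e_0}=1$, define elements $h_c$ by $h_ik_{ie}=h_e$. The maps $\operatorname{ad}(h_i)\varphi_i$ agree on edge groups and define an endomorphism $\chi$.

Add the bags one at a time, starting from $e_0$. When $\Omega_i$ is attached along $e$, the map $\operatorname{ad}(h_e)^{-1}\chi$ restricts to automorphisms of both factors, of the edge group, and of their intersections with $A_Y$. Hence $\chi\in\mathcal A(S,Y)$, and it preserves $A_{S_1}$, $A_{S_2}$ and $A_D$. By construction, $\chi^{-1}\varphi$ is a tree automorphism.

By induction, Step 1 applies to each $\chi|_{A_{S_j}}\in\mathcal A(S_j,Y\cap S_j)$. The two resulting extensions of $\chi|_{A_D}$ glue to $\chi_0\in\mathcal A(S,Y\cap D)$. The automorphism $\chi_0^{-1}\chi$ fixes $A_D$ pointwise and preserves both sides. It is therefore a product of two automorphisms, each trivial on one side, lying in $\mathcal A(S,Y\cap S_1)$ and $\mathcal A(S,Y\cap S_2)$. Induction applies to these two and to $\chi_0$.

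**Step 3: $Y$ spans a complete graph.** By Theorem C(2) for $A_Y$, we may assume that $\varphi$ fixes $Y$. Take $g_n=1$ for cells in $Y$, and induct on $\sum_n|\operatorname{supp}g_n|$. If this sum is zero, $\varphi$ is the identity.

For $s\notin Y$, put $Y_s=Y\cap s^\perp$. We have:

* $g_n$ commutes with every $y\in n\cap Y$;
* the $g_n$ with $s\in n$ lie in one left coset of $P_{Y_s}$, by (R2);
* these $g_n$ lie in $N_{Y_s}$, because for $y\in Y_s$ comparison with $g_{\{s,y\}}$ gives $g_n^{-1}yg_n\in A_{Y_s}$.

Fix a component $T$ of some $\operatorname{supp}g_n$. Call a cell *marked* if $T$ is a component of the support of its conjugator. For a marked cell, let $h_n=\rho_T(g_n)$ be the $T$-factor of $g_n$. It commutes with $n\cap Y$, by (R2) and the direct product decomposition.

Suppose a marked cell $n$ has $T\subseteq Y_s$ for every $s\in n\setminus Y$. Then $h_n$ centralises $n$, and deleting it from $g_n$ lowers the sum. So we may assume that there is a vertex $s\notin Y$ that lies in a marked cell and has $T\not\subseteq Y_s$. Let $B$ be a maximal $\Gamma$-connected set of such vertices. By Lemma 6.3(1), every cell meeting $B$ is marked.

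Let $T_0$ be the set of $\Gamma$-neighbours of $B$ in $T$. Every other neighbour of $B$ outside $B$ lies in $T^\perp$. For neighbours outside $Y$ this follows from maximality of $B$, and for neighbours in $Y\setminus T$ it follows from (R2).

*Claim: there are $z\in P_T\cap Z_{T_0}$ and a cell $n$ meeting $B$ with $\operatorname{supp}(z^{-1}h_n)\ne T$.*

Order $B$ as $s_1,s_2,\dots$ with $\Gamma$-connected initial segments. Make a list of subsets of $T$: for each $s_j$ in turn, list $Y_{s_j}\cap T$, followed by the singletons $\{y\}$ for its $\Gamma$-neighbours $y\in T$. The union of the list is $T_0$.

Consider an initial part of the list, ending with an entry belonging to $s_j$, and let $J$ be its union. The $h_n$ for cells meeting $\{s_1,\dots,s_j\}$ lie in one left coset of $P_J$. Each listed set generates a subgroup normalised by one of these $h_n$. So every $h$ in the coset satisfies $h^{-1}A_Jh\subseteq A_J$, and the coset lies in $N_J$.

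If $T_0\ne T$, apply this to the whole list. By (R1) the coset is $zP_{T_0}$ with $z\in P_T\cap Z_{T_0}$, which proves the claim. If $|T|=1$, take $z=h_n$ for any cell meeting $B$.

Otherwise $T_0=T$ and every listed set is proper. Let $J'$ be the first entry that completes the union to $T$, and let $J$ be the union of the earlier entries. If $J'$ is the entry $Y_{s_j}\cap T$, let $n$ be an edge from $s_j$ to an earlier vertex of $B$. If it is an entry $\{y\}$ belonging to $s_j$, let $n=\{s_j,y\}$. In both cases $h_n\in N_J\cap N_{J'}$. Lemma 6.3(3) and (2) give a suitable $z$, central in $A_T$. This proves the claim.

The element $z$ commutes with all neighbours of $B$ outside $B$. So conjugating $B$ by $z$ and fixing the other generators defines a tree automorphism $\tau$. The automorphism $\varphi\tau^{-1}$ fixes $Y$. Its conjugators are $z^{-1}g_n$ on cells meeting $B$, and $g_n$ elsewhere. No support has grown and at least one has shrunk. This completes the induction. ∎

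### 6.3. Proof of Proposition 6.2

**Lemma 6.4.** *Let $S=S_1\cup S_2$ be a tree decomposition with two bags, and put $D=S_1\cap S_2$. If $r\in A_{S_1}$ and $rDr^{-1}\subseteq S_1$, then $S_1\cup rS_2r^{-1}\sim S$, and $S_1$ and $rS_2r^{-1}$ form a tree decomposition of the new generating set.*

*Proof.* By Theorem B in $A_{S_1}$, it suffices to treat $r=\Delta_Q^{\pm1}$ with $Q\subseteq S_1$ and $D\subseteq Q\cup Q^\perp$. As an operation on sets, this conjugates $B=S_2\setminus(Q\cup Q^\perp)$ by $r$ and fixes $S\setminus B$. No edge joins $B$ to $C=S_1\setminus(Q\cup Q^\perp)$. So it is an elementary twist or its inverse. If $B$ or $C$ is empty, it is the identity or a conjugation. The new splitting is the $r$-conjugate of the old one. ∎

Let $\varphi$ be a tree automorphism. Contract edges of its decomposition until no bag lies in a neighbouring bag. If one bag remains, $\varphi$ is inner and we are done.

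Otherwise the bags $\Omega_i$ and $\varphi(\Omega_i)$ give two reduced $A$-trees with the same vertex stabilisers. In each tree a vertex is determined by its stabiliser, so we regard both as trees on $\mathcal V=\bigsqcup_iA/A_{\Omega_i}$.

These trees are irreducible, since edge groups have infinite index in vertex groups, and their quotients are trees. Their common deformation space is therefore non-ascending (see [JMS, §1.2]). In a non-ascending deformation space, any two reduced trees are joined by finitely many *slides* [GL, Theorem 7.2]. A slide takes edges $e=vw$ and $f=vu$ in different orbits, with $\operatorname{Stab}f\subseteq\operatorname{Stab}e$, and equivariantly replaces $f$ by $wu$.

The *preferred sets* at a vertex $v\in A/A_{\Omega_i}$ are the sets $h\Omega_ih^{-1}$ with $h\in v$. Say that an Artin generating set $U$ is *adapted* to an $A$-tree on $\mathcal V$ if preferred sets at the vertices of some fundamental subtree $F$ form a tree decomposition of $\Gamma_U$. Thus $S$ and $\varphi(S)$ are adapted to the first and last trees.

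Lemma 6.4 provides a *basic move*. Let $f$ be an edge of $F$ at $v$, and let $r\in\operatorname{Stab}v$ satisfy $r\Omega_fr^{-1}\subseteq\Omega_v$. Translating $f$ and the branch beyond it by $r$ gives a twist equivalent generating set adapted to the same tree. Two statements finish the proof.

*If $U$ is adapted to a tree, some $U'\sim U$ is adapted to any given slide of that tree.* Conjugate $U$ so that $e\subseteq F$. Write $f=hf_0$, with $f_0$ an edge of $F$ at $v$ and $h\in\operatorname{Stab}v$. Then $hA_{\Omega_{f_0}}h^{-1}\subseteq A_{\Omega_e}$. Theorem B in $\operatorname{Stab}v$ gives $h=h'r$, with $h'\in\operatorname{Stab}e$ and $r\Omega_{f_0}r^{-1}\subseteq\Omega_e$. Replacing $f$ by $rf_0$ does not change the slide. After a basic move, $F$ contains $e$ and $f$, and $\Omega_f\subseteq\Omega_e$. Reattaching $f$ at $w$ gives another tree decomposition of the same generating set, as required.

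*Two sets $U,U'$ adapted to the same tree are twist equivalent.* After a conjugation, their fundamental subtrees $F,F'$ share a vertex with the same bag. Suppose they agree, with bags, on a subtree, and let $f=vu$ be an edge of $F$ leaving it at $v$. The edge of $F'$ in the orbit of $f$ is $hf$ for some $h\in\operatorname{Stab}v$. By Theorem B, we may change $h$ within $h\operatorname{Stab}f$ so that it conjugates the edge set $D=\Omega_f$ to the edge set of $hf$. A basic move on $U'$ then makes these edges and their sets equal.

The bags at $u$ are now $\Omega_u$ and $\Omega'_u=k\Omega_uk^{-1}$, with $k\in\operatorname{Stab}u$. Since $kDk^{-1}\subseteq\Omega'_u$, a basic move on $U'$ at $u$ translates the side containing $v$ by $k$. Conjugating everything by $k^{-1}$ restores that side and makes the bag at $u$ equal to $\Omega_u$. The subtree of agreement has grown, and induction finishes the proof. ∎

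This completes the proof of Theorem C.

## 7. Proofs of Theorem A and Corollary D

**Proof of Theorem A.** The subgroup $P$ is generated by the squares of the reflections, so it is the same for $S$ and $U$. Thus $\bar S$ and $\bar U$ are Coxeter generating sets of $W=A/P$ with the same reflections.

We check the hypothesis of Theorem 1.1. Let $u,v\in U$ have finite label $m$, and put $H=\langle\bar u,\bar v\rangle$. A finite subgroup generated by two distinct reflections lies in a finite parabolic subgroup of rank two. So $H\subseteq H'\subseteq H''$, where $H'$ is such a subgroup for $\bar S$ and $H''$ is one for $\bar U$. As $H$ is itself $\bar U$-parabolic of rank two, all three are equal.

By Lemma 5.1, the walls of $\bar u$ and $\bar v$ in the geometric representation for $\bar S$ meet at angle $\pi/m$. They therefore bound a chamber of the dihedral group $H'$, which has order $2m$. Hence $\{\bar u,\bar v\}$ is conjugate into $\bar S$.

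By Theorem 1.1, twists and a conjugation carry $\bar S$ to $\bar U$. Each of them lifts to $A$ and preserves $R_S$. So we may assume $\bar S=\bar U$. The resulting bijection $S\to U$ preserves labels and defines an automorphism $\varphi$ acting trivially on $W$.

Write $\varphi(s)=gtg^{-1}$ with $t\in S$. Replacing $g$ by $gt$ if necessary, assume that $w=\bar g$ is shortest in $wW_{\{t\}}$. By (C3), $\mathbf wt\mathbf w^{-1}=s$. So $\varphi(s)$ is the conjugate of $s$ by $g\mathbf w^{-1}\in P$. Thus $\varphi$ is pure, and $U=\varphi(S)\sim S$ by Theorem C(3). ∎

**Proof of Corollary D.** The first assertion is immediate from Theorem A. A twist acts on labelled graphs by an explicit rule, and it preserves the number of vertices and the multiset of labels. So each twist class of graphs is finite and can be enumerated.

Consider the graph whose vertices are the conjugacy classes of Artin generating sets with reflection set $R_S$, and whose edges are elementary twists. It is locally finite, and it is connected by Theorem A. The automorphisms preserving $R_S$ act on it with finitely many orbits. Each vertex stabiliser is generated by inner automorphisms and finitely many graph automorphisms, so it is finitely generated. Hence the whole group is finitely generated. ∎
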